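\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cU}{\mathcal U}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Sha}{\mathrm{III}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\cores}{cores}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\diag}{diag}

\title[Lifting mod 2 Galois representations]{Lifting mod 2 Galois representations with values in reductive groups}
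\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a reductive group whose Dynkin diagram has no double edge. We prove that every mod $2$ Galois representation of a local or global field with values in $G$, or in an $L$-group with identity component $G$, lifts modulo $4$ once the Galois action on $G$ is twisted by the cyclotomic character. We then determine the split groups of this kind for which no twist is needed. Over $\Q$, the almost simple exceptions are $SL_{4m+2}/\mu_d$ with $d$ odd, the spin and half-spin groups of type $D_{4m+2}$, and the simply connected group of type $E_7$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The lifting problem}

Let $\Gamma_F$ be the absolute Galois group of a field $F$. A question of Khare and Serre asks whether every continuous representation $\Gamma_F\to GL_n(\F_p)$ lifts to $GL_n(\Z/p^2)$. The answer is positive for $n=2$ \cite{Kh97} and for $p=2$, $n\le 4$ \cite{DF22}. Merkurjev and Scavia \cite{MS24, MS25} found counterexamples for all larger $n$ over suitable fields, and De Clercq \cite{DC26} found some with $\Gamma_F$ abelian.

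The fields of most interest are the local and global ones. B\"ockle \cite{Bo03} gave a positive answer for local fields, and for global fields under additional hypotheses; see also \cite{KL20, EG23}. In the Langlands program $GL_n$ is replaced by a reductive group. In this generality Fakhruddin, Khare and Patrikis \cite{FKP21, FKP22} construct lifts over global fields, even to characteristic zero, when $p$ is large compared with the root datum and the representation satisfies suitable conditions.

\subsection{The goal}

We study the problem for reductive groups at the prime $p=2$, with no condition on the image or on the ramification of the representation.

Let $k$ be a finite field of characteristic $2$ and put $W_2=W(k)/4$. Let $G$ be a pinned split connected reductive group over $\Z$, with maximal torus $T$, character lattice $X$, roots $\Phi$ and simple roots $\Pi$. We assume throughout that
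\begin{equation}\label{eq:type}
\Phi \text{ has no component of type } B_n,\ C_n\ (n\ge2) \text{ or } F_4.
\end{equation}
Let $F$ be a local or global field of characteristic different from $2$. (In characteristic $2$ there is no obstruction to lifting.) Let $\Delta$ be a finite group acting on $G$ by pinned automorphisms. All homomorphisms and cochains on Galois groups are continuous. We consider homomorphisms
\[
\rho:\Gamma_F\longrightarrow G(k)\rtimes\Delta .
\]
A \emph{plain lift} of $\rho$ is a homomorphism $\Gamma_F\to G(W_2)\rtimes\Delta$ which reduces to $\rho$. Plain lifts need not exist, already for $G=SL_2$ and $F=\Q$.

The torus $T_\ad=\Hom(\Z\Phi,\Gm)$ acts on $G$. Let $\theta:\Gm\to T_\ad$ be the cocharacter with $\alpha(\theta(z))=z$ for all $\alpha\in\Pi$, and let $\chi:\Gamma_F\to(\Z/4)^\times$ be the cyclotomic character. A \emph{cyclotomic lift} of $\rho$ is a homomorphism
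\[
\Gamma_F\longrightarrow \big(G(W_2)\rtimes_\theta\Gm(W_2)\big)\rtimes\Delta
\]
which reduces to $\rho$ and has $\Gm$-component $\chi$. When $G\rtimes\Delta$ is the $L$-group of a reductive group over $F$, the group $(G\rtimes_\theta\Gm)\rtimes\Delta$ is its $C$-group in the sense of Buzzard and Gee \cite{BG14}, in the presentation of \cite{Zh20}.

\subsection{The main results}

Our first result says that the cyclotomic twist removes every obstruction.

\begin{thm}[Theorems~\ref{thm:local} and \ref{thm:global}]\label{thm:A}
Every homomorphism $\rho:\Gamma_F\to G(k)\rtimes\Delta$ has a cyclotomic lift.
\end{thm}

This covers the $L$-groups of all forms of the groups of types $A$, $D$, $E$ and $G_2$, including unitary and even orthogonal groups. It leads to an exact criterion for plain lifts in the split case.

\begin{thm}[Theorem~\ref{thm:class}]\label{thm:B}
Let $F$ be a global field. Every homomorphism $\Gamma_F\to G(k)$ lifts to $G(W_2)$ if and only if one of the following holds:
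\begin{enumerate}
\item $-1$ is a square in $F$;
\item no sum of an odd number of distinct simple roots lies in $2X$.
\end{enumerate}
\end{thm}

For example, all homomorphisms $\Gamma_\Q\to SL_n(\F_2)$ lift to $SL_n(\Z/4)$ exactly when $n\not\equiv2\pmod 4$. Those with values in $SO_{2n}$, $G_2$, $E_6$ or $E_8$ always lift. The almost simple exceptions are listed in Corollary~\ref{cor:list}.

For many groups no new ramification is needed. Let $\ft$ and $\ft_\ad$ be the Lie algebras of $T$ and $T_\ad$ over $k$, and consider the condition
\begin{equation}\label{eq:section}
\ft\to\ft_\ad \text{ has a $\Delta$-equivariant linear section.}
\end{equation}
It holds if $G$ is adjoint, and also if $\Delta=1$ and the center of $G_k$ is smooth.

\begin{thm}[Theorem~\ref{thm:ram}]\label{thm:C}
Let $F$ be a global field and assume \eqref{eq:section}. Let $S$ be a finite nonempty set of places containing those above $2$ and $\infty$. If $\rho$ is unramified outside $S$, then it has a plain lift which is unramified outside $S$.
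\end{thm}

The proofs relate the obstruction to an invariant quadratic form on the coadjoint representation. Several ingredients are classical. The pairs $(g,f)$ of Section~\ref{sec:cocycle} are modelled on Weil's pseudo-symplectic group \cite{We64}, and $g\mapsto gr-r$ is the usual cocycle of a Poisson--Lie group. The cochain $Q$ of Section~\ref{sec:cochain} is modelled on the coboundary map of a Heisenberg group, studied by Zarhin \cite{Za74} and by Poonen and Rains \cite{PR11}. Morgan and Smith \cite{MoS21} use such groups to study Cassels--Tate pairings. Our key step is Proposition~\ref{prop:f}. It matches the failure of a quadratic refinement of $gr-r$ to be a cocycle with the carries of Witt vector addition and the Frenkel--Kac signs \cite{FK80}.

\subsection{Further questions}

We do not know whether Theorem~\ref{thm:A} holds without \eqref{eq:type}, for instance for $GSp_{2n}$. Our proof needs an invariant integral quadratic form which is odd on every root, and in types $B$, $C$ and $F_4$ every such form is even on the long roots. We also do not address lifts modulo $8$.

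\subsection{The organization}

Section~\ref{sec:obs} introduces the obstruction class, recalls the duality theorems and makes some reductions. The quadratic cocycle is constructed in Section~\ref{sec:cocycle}. In Section~\ref{sec:cochain} it is used to write the cup product of the obstruction with a $1$-cocycle as an explicit coboundary.

Theorems~\ref{thm:A} and \ref{thm:C} are proved in Section~\ref{sec:lifts}, and Theorem~\ref{thm:B} in Section~\ref{sec:plain}.

\section{The obstruction class}\label{sec:obs}

In this section we express the problem cohomologically and reduce it to unipotent representations in simply laced groups.

\subsection{Definition of the class}

For a smooth group scheme $H$ over $W(k)$, we write $\iota$ for the isomorphism ``$Y\mapsto1+2Y$'' from $\operatorname{Lie}(H_k)$ onto the kernel of the surjection $H(W_2)\to H(k)$. Put $\fg=\operatorname{Lie}(G_k)$. Write $\chi=(-1)^\eps$, so that $\eps\in\Hom(\Gamma_F,\F_2)$ is the Kummer class of $-1$.

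Let $\Gamma$ be either $\Gamma_F$ or, for $S$ as in Theorem~\ref{thm:C}, the Galois group $\Gamma_S$ of the maximal extension of $F$ unramified outside $S$. Given $\rho:\Gamma\to G(k)\rtimes\Delta$, write $\rho(\sigma)=c_\sigma\delta_\sigma$. Choose lifts $\hat c_\sigma\in G(W_2)$ depending continuously on $\sigma$, and put
\begin{equation}\label{eq:o}
\hat\rho(\sigma)=\hat c_\sigma\,\theta(\chi(\sigma))\,\delta_\sigma,
\qquad
\hat\rho(\sigma)\hat\rho(\tau)=\iota(o(\sigma,\tau))\,\hat\rho(\sigma\tau).
\end{equation}
The products are taken in $(G\rtimes T_\ad)(W_2)\rtimes\Delta$. Then $o$ is a $2$-cocycle with values in $\fg$, on which $\Gamma$ acts through $\rho$. Its class
\[
o(\rho)\in H^2(\Gamma,\fg)
\]
vanishes if and only if $\rho$ has a cyclotomic lift defined on $\Gamma$. Omitting $\theta(\chi(\sigma))$ gives the obstruction $o_{\rm pl}(\rho)$ to a plain lift.

\begin{lem}\label{lem:twist}
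If there is a $\Delta$-invariant $h\in\ft$ with $\alpha(h)=1$ for all $\alpha\in\Pi$, then $o(\rho)=o_{\rm pl}(\rho)$. In particular, this is so under \eqref{eq:section}.
\end{lem}

\begin{proof}
The image of $\iota(h)$ in $T_\ad(W_2)$ is $\theta(-1)$. Hence $z=\iota(h)\theta(-1)$ is central and $z^2=1$. Multiplying $\hat\rho(\sigma)$ by $z^{\eps(\sigma)}$ does not change the cocycle, and gives a lift of $\rho(\sigma)$ in $G(W_2)\rtimes\Delta$. Under \eqref{eq:section}, take for $h$ the image of $d\theta(1)$ under the section.
\end{proof}

\subsection{Duality}\label{subsec:duality}

Let $M$ be a finite $k[\Gamma]$-module and $M^*$ its $k$-linear dual. The trace $k\to\F_2$ identifies $M^*$ with the Cartier dual of $M$. We use the following results; see \cite[Chapter~I, Corollary~2.3, Theorem~2.13 and \S4]{Mi06}.

\smallskip
\noindent\emph{Local duality.} If $F$ is local, a class $o\in H^2(\Gamma_F,M)$ is zero as soon as $o\cup\varphi=0$ in $H^2(\Gamma_F,k)$ for every invariant $\varphi\in M^*$.

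\smallskip
\noindent\emph{Poitou--Tate duality.} Let $F$ be global. Let $v$ run over all places if $\Gamma=\Gamma_F$, and over $S$ if $\Gamma=\Gamma_S$. Write $\Gamma_v$ for the local Galois groups, and put
\[
\Sha^i(M)=\ker\Big(H^i(\Gamma,M)\to\prod_vH^i(\Gamma_v,M)\Big).
\]
Let $\inv_v:H^2(\Gamma_v,k)=\Br(F_v)[2]\otimes k\to k$ be the local invariant. Let the cocycles $o$ and $u$ represent classes in $\Sha^2(M)$ and $\Sha^1(M^*)$. Choose a $2$-cochain $R$ with $dR=o\cup u$, and elements $\varphi_v\in M^*$ with $u|_{\Gamma_v}=d\varphi_v$. Then the trace to $\F_2$ of
\begin{equation}\label{eq:PT}
\sum_v\inv_v\big[\,R|_{\Gamma_v}+o|_{\Gamma_v}\cup\varphi_v\,\big]
\end{equation}
is independent of the choices, and defines a perfect pairing between $\Sha^2(M)$ and $\Sha^1(M^*)$.

\smallskip
\noindent\emph{Permutation modules.} If $F$ is global, $\Gamma=\Gamma_F$ and $M$ is a permutation module, then
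\begin{equation}\label{eq:perm}
\Sha^1(M)=\Sha^2(M)=0 .
\end{equation}
Indeed, Shapiro's lemma reduces this to $M=k$ over finite extensions of $F$, where it follows from Chebotarev's theorem and the Hasse principle for Brauer groups. Finally, the local invariants of a class in $H^2(\Gamma_F,k)$ add up to zero, by reciprocity.

\subsection{Some reductions}

Let $U$ be the unipotent radical of the Borel subgroup of the pinning. We introduce the hypothesis
\begin{equation}\label{eq:H}
\begin{gathered}
\Phi\text{ is simply laced with no component of type }A_{2m},\\
\Delta\text{ is a $2$-group, and }\rho(\Gamma)\subseteq U(k)\rtimes\Delta .
\end{gathered}
\end{equation}

\begin{prop}\label{prop:reduce}
In order to prove that $o(\rho)=0$ for all $G$ and $\rho$ over all local fields, or over all global fields, one may assume \eqref{eq:H}. The same is true for the groups $\Gamma_S$ and the $G$ satisfying \eqref{eq:section}.
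\end{prop}

\begin{proof}
Restriction to an open subgroup of odd index is injective on $H^2(-,\fg)$. So we may assume that $\rho(\Gamma)$ is a $2$-group, and replace $\Delta$ by the image of $\Gamma$. Then $U(k)\rtimes\Delta$ is a Sylow $2$-subgroup of $G(k)\rtimes\Delta$. After conjugation by $G(k)$, it contains $\rho(\Gamma)$.

Let $\Phi_a$ be the union of the components of type $A_{2m}$ or $G_2$, and let $G_a$ be the simply connected group with root system $\Phi_a$. Let $X_b\subseteq X$ be the annihilator of $\Phi_a^\vee$. Let $G_b$ be the quotient of $G$ with character lattice $X_b$ and root system $\Phi\setminus\Phi_a$. The fundamental group of $\Phi_a$ has odd order, so $\Z\Phi_a\oplus X_b$ has odd index in $X$. Hence the central isogenies
\[
G\longrightarrow (G_a)_\ad\times G_b\longleftarrow G_a\times G_b
\]
are isomorphisms on Lie algebras over $k$. They also identify the groups $U$, and they respect the actions of $\Delta$ and $\theta$. Thus it suffices to treat $G_a$ and $G_b$ separately. The group $G_b$ satisfies \eqref{eq:H}, and it inherits \eqref{eq:section} if $G$ has that property. For $G_a$ we have $\ft=\ft_\ad$, so $o=o_{\rm pl}$ by Lemma~\ref{lem:twist}.

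We embed each simple factor $H$ of $G_a$ in an adjoint group $H^\sharp$ over $W(k)$.

If $H=G_2$, let $H^\sharp$ be of type $D_4$, with $H$ the fixed group of triality. As $3$ is invertible, $\operatorname{Lie}(H_k)$ is a direct summand of the $H$-module $\operatorname{Lie}(H^\sharp_k)$.

If $H=SL_{2m+1}$, let $H^\sharp=PGL_{2m+2}$ and use $g\mapsto\diag(g,1)$. The pinned involution of $H$ is $g\mapsto J\,{}^tg^{-1}J^{-1}$ with $J$ symmetric. The matrix $\diag(J,1)$ extends it to an outer involution of $H^\sharp$. The block decomposition
\[
\mathfrak{pgl}_{2m+2}=\mathfrak{sl}_{2m+1}\oplus k\oplus\big(k^{2m+1}\oplus(k^{2m+1})^*\big)
\]
is stable under $H$ and this involution.

Let $G^\sharp$ be the product of the $H^\sharp$. We obtain a pinned action of $\Delta$ on $G^\sharp$ and a homomorphism $G_a\rtimes\Delta\to G^\sharp\rtimes\Delta$ over $\Delta$, which is split injective on Lie algebras as a map of $\Gamma$-modules. So the plain obstruction for $G_a$ vanishes if that for $G^\sharp$ does. The group $G^\sharp$ is adjoint. Hence it satisfies \eqref{eq:section}, and its two obstructions agree. After a conjugation it satisfies \eqref{eq:H}.
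\end{proof}

\section{A quadratic cocycle modulo $4$}\label{sec:cocycle}

In this section and the next we assume \eqref{eq:H}. We attach a quadratic form to each element of a Sylow $2$-subgroup of $(G\rtimes T_\ad)(W_2)\rtimes\Delta$.

\subsection{Coloring the Dynkin diagram}

\begin{lem}\label{lem:color}
There is a $\Delta$-stable partition $\Pi=\Pi_0\sqcup\Pi_1$ such that every edge joins $\Pi_0$ to $\Pi_1$, and such that the map
\[
A:k\Pi_1\longrightarrow k\Pi_0,\qquad \beta\mapsto\text{the sum of the neighbors of }\beta,
\]
is injective, with cokernel a permutation module for $\Delta$.
\end{lem}

\begin{proof}
Call a node an end if it has at most one neighbor. Each component of the diagram is a tree with at most three ends. As type $A_{2m}$ is excluded, its two color classes contain different numbers of ends. We put the class with fewer ends in $\Pi_1$. This rule is $\Delta$-invariant. The set $\Pi_1$ contains no isolated node, and at most one end of each component.

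The map $A$ is defined over $\F_2$. If it is not injective, there is a nonempty $J\subseteq\Pi_1$ such that each node of $\Pi_0$ has an even number of neighbors in $J$. The edges meeting $J$ form a nonempty forest. All its leaves lie in $J$, so they are ends of the diagram. A tree of this forest has at least two leaves, which is a contradiction.

The cokernel is a direct sum over the components of the diagram. The stabilizer of a component in the $2$-group $\Delta$ acts on it through a group of order at most $2$. Every $k[\Z/2]$-module is a permutation module, and the last assertion follows by inducing to $\Delta$.
\end{proof}

Define a $\Delta$-invariant bilinear form $E$ on $\Z\Phi$ by its values on simple roots: $E(\alpha,\alpha)=1$, $E(\alpha,\beta)=-1$ if $\alpha\in\Pi_0$ and $\beta\in\Pi_1$ are neighbors, and $E(\alpha,\beta)=0$ otherwise. The map $\alpha\mapsto\alpha^\vee$ extends additively to $\Z\Phi$, and
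\[
E(\gamma,\eta)+E(\eta,\gamma)=\langle\gamma,\eta^\vee\rangle .
\]
In particular $E(\gamma,\gamma)=1$ for every root $\gamma$.

By the construction of Frenkel and Kac (\cite{FK80}, \cite[\S7.8]{Ka90}), the pinning extends to a Chevalley basis $(e_\alpha)$ with $[e_\alpha,e_{-\alpha}]=\alpha^\vee$ and
\begin{equation}\label{eq:FK}
[e_\alpha,e_\beta]=(-1)^{E(\alpha,\beta)}e_{\alpha+\beta}
\qquad(\alpha,\ \beta,\ \alpha+\beta\in\Phi^+).
\end{equation}
These relations determine the basis from the pinning, so $\Delta$ permutes it. We denote the corresponding root homomorphisms by $x_\alpha$.

\subsection{The tensor $r$}

Put $G'=G\rtimes T_\ad$. This is a split reductive group with maximal torus $T\times T_\ad$ and character lattice $X'=X\oplus\Z\Phi$. Its roots are $\alpha'=(\alpha,\alpha)$, with coroots $(\alpha^\vee,0)$. Define a bilinear form on $X'$ by
\[
r_0\big((x,\gamma),(y,\eta)\big)=\langle x,\eta^\vee\rangle-E(\eta,\gamma).
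\]
Writing ${}^t$ for the transpose, we have
\begin{equation}\label{eq:r0}
r_0(\alpha',\beta')=E(\alpha,\beta),\qquad
(r_0+r_0^t)\big(\alpha',(y,\eta)\big)=\langle y,\alpha^\vee\rangle .
\end{equation}
We regard $r_0$ as a tensor in the square of the Cartan subalgebra, and put
\[
r=r_0+\sum_{\alpha\in\Phi^+}e_\alpha\otimes e_{-\alpha}\ \in\ \operatorname{Lie}(G')\otimes\operatorname{Lie}(G').
\]
This tensor is $\Delta$-invariant.

Let $\fg'=\operatorname{Lie}(G'_k)$, and put
\[
V'=(\fg')^*,\qquad D=\fg^\perp=\ft_\ad^*=k\Pi,\qquad V=V'/D=\fg^* .
\]
The group $G'$ acts trivially on $D$, and $\Delta$ permutes the basis $\Pi$. Elements of $\fg'\otimes\fg'$ are bilinear forms on $V'$, and elements of $\Sym^2\fg'$ are quadratic forms on $V'$.

\begin{lem}\label{lem:inv}
The quadratic form $q(v)=r(v,v)$ on $V'$ and its polar form $b=r+r^t$ are invariant under the group scheme $G'_k\rtimes\Delta$. In particular, $gr-r$ is alternating for every point $g$ of $G'_k$.
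\end{lem}

\begin{proof}
By \eqref{eq:r0}, the span of the roots in $X'\otimes\Q$ is orthogonal under $r_0+r_0^t$ to the annihilator of the coroots, and carries the standard form. Thus over $\Q$ the tensor $r+r^t$ is the sum of the Casimir tensor of the derived algebra and a tensor in the square of the center. So it is invariant, and so is $q(v)=\frac12(r+r^t)(v,v)$. Since $G'$ is flat over $\Z$, the form $q$ is invariant over $\Z$, and hence over $k$.
\end{proof}

The polarization map
\[
\pol:\Sym^2\fg'\longrightarrow\fg'\otimes\fg',\qquad YZ\mapsto Y\otimes Z+Z\otimes Y,
\]
has the alternating forms as its image and the squares $Y^2$ as its kernel. We grade all these spaces by the root lattice. The weights of the kernel lie in $2\Phi\cup\{0\}$.

\begin{lem}\label{lem:P}
For $\gamma\in\Phi^+$ there is a unique $P_\gamma\in\Sym^2\fg'$ of weight $\gamma$ with
\[
x_\gamma(t)r-r=t\pol(P_\gamma),
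\]
where $t$ is an indeterminate. It has the form
\[
P_\gamma=h_\gamma e_\gamma+\sum_{\{\mu,\nu\}\subseteq\Phi,\ \mu+\nu=\gamma}c_{\mu\nu}\,e_\mu e_\nu ,
\]
with $h_\gamma$ in the Cartan subalgebra. Moreover, $\alpha'(h_\gamma)=E(\alpha,\gamma)$ in $k$ for all roots $\alpha$, and $c_{\mu\nu}=1$ if $\mu$ and $\nu$ are both positive.
\end{lem}

\begin{proof}
The coefficient of $t^i$ in $x_\gamma(t)r-r$ is alternating of weight $i\gamma$. As $\Phi$ is simply laced, the only tensors of weight $i\gamma$ with $i\ge2$ are the multiples of $e_\gamma\otimes e_\gamma$, and a nonzero one is not alternating. So only the linear term survives. It has a unique preimage of weight $\gamma$ under $\pol$, because $\gamma\notin2\Phi$. In characteristic $2$ the linear term is
\[
e_\gamma\otimes r_0(\gamma',\cdot)+r_0(\cdot,\gamma')\otimes e_\gamma
+\sum_{\mu>0}\big([e_\gamma,e_\mu]\otimes e_{-\mu}+e_\mu\otimes[e_\gamma,e_{-\mu}]\big).
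\]
Its part with first factor in the Cartan subalgebra gives $h_\gamma=r_0(\cdot,\gamma')$. For positive $\mu,\nu$ with $\mu+\nu=\gamma$, the tensor $e_\mu\otimes e_\nu$ occurs once, as $e_\mu\otimes[e_\gamma,e_{-\mu}]$. Now use \eqref{eq:r0}.
\end{proof}

\subsection{Construction of the cocycle}

Let $\cU$ be the preimage of $U(k)$ in $G'(W_2)$. It acts on $\fg'$ through $U(k)$.

\begin{prop}\label{prop:f}
There is a map $f:\cU\rtimes\Delta\to\Sym^2\fg'$ such that:
\begin{enumerate}
\item $f(gg')=f(g)+g\,f(g')$;
\item $\pol f(g)=gr-r$;
\item $f(\iota(Y))=Y^2$ for all $Y\in\fg'$;
\item if $g\in\cU$ has image $\iota(\lambda)$ in $T_\ad(W_2)$, and $\delta\in\Delta$, then $f(g\delta)$ restricts to $\lambda^2$ on $D=\ft_\ad^*$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider the group
\[
\cP=\{(g,P)\in\cU\times\Sym^2\fg'\mid\pol P=gr-r\},
\]
with product $(g,P)(g',P')=(gg',P+gP')$. The pairs $(\iota(Y),Y^2)$, for $Y\in\fg'$, form a normal subgroup $\cN$. Let $[t]\in W_2$ be the Teichm\"uller lift of $t\in k$, and put
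\[
\xi_\gamma(t)=\big(x_\gamma([t]),\,tP_\gamma\big)\in\cP\qquad(\gamma\in\Phi^+).
\]
The group $U(k)$ is presented by the generators $x_\gamma(t)$, the additivity relations and the Chevalley commutator relations; see \cite[\S3]{St68}.

\smallskip
\noindent{\bf Claim.} The $\xi_\gamma(t)$ satisfy these relations modulo $\cN$.

\smallskip
We begin with additivity. In $W_2$ we have $[s]+[t]=[s+t]+2[\sqrt{st}\,]$. If $\mu+\nu=\gamma$, then $e_\gamma$ commutes with $e_\mu$ and $e_\nu$. So Lemma~\ref{lem:P} gives
\[
x_\gamma(s)P_\gamma=P_\gamma+sE(\gamma,\gamma)e_\gamma^2=P_\gamma+se_\gamma^2 .
\]
Hence
\[
\xi_\gamma(s)\xi_\gamma(t)=\big(\iota(\sqrt{st}\,e_\gamma),\ st\,e_\gamma^2\big)\,\xi_\gamma(s+t),
\]
and the first factor on the right lies in $\cN$.

Now let $\alpha\ne\beta$ be positive roots, and put $\gamma=\alpha+\beta$. We must compare
\begin{equation}\label{eq:comm}
\xi_\alpha(s)\xi_\beta(t)\qquad\text{and}\qquad\xi_\beta(t)\xi_\alpha(s)\xi_\gamma(st).
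\end{equation}
Terms with the index $\gamma$ are omitted if $\gamma$ is not a root. The second components in \eqref{eq:comm} differ by
\[
Z=t\,(x_\alpha(s)-1)P_\beta+s\,(x_\beta(t)-1)P_\alpha+st\,x_\beta(t)x_\alpha(s)P_\gamma .
\]
The commutator relation holds in $U(k[s,t])$, so $\pol Z=0$ as a polynomial in $s$ and $t$. Only monomials $s^it^j$ with $i,j\ge1$ occur in $Z$. The coefficient of such a monomial is a square of weight $i\alpha+j\beta$, so it vanishes unless $i\alpha+j\beta\in2\Phi$. The roots in the plane of $\alpha$ and $\beta$ form a system of type $A_1\times A_1$ or $A_2$. Hence this happens only when $\gamma$ is a root and $i=j=2$.

If $\gamma$ is not a root, it follows that the two elements \eqref{eq:comm} are equal. Suppose that $\gamma$ is a root. Only the third term of $Z$ contributes to $s^2t^2$. Its contribution is $e_\beta\cdot(e_\alpha\cdot P_\gamma)$, with the Lie algebra acting by derivations. The monomial $h_\gamma e_\gamma$ of $P_\gamma$ yields $E(\alpha,\gamma)e_\gamma^2$, the monomial $e_\alpha e_\beta$ yields $e_\gamma^2$, and no other monomial can yield $e_\gamma^2$. Since $E(\alpha,\gamma)=1+E(\alpha,\beta)$, we obtain
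\[
Z=Y^2,\qquad Y=E(\alpha,\beta)\,st\,e_\gamma .
\]
On the other hand, \eqref{eq:FK} gives
\[
x_\alpha([s])x_\beta([t])=x_\beta([t])x_\alpha([s])\,x_\gamma\big((-1)^{E(\alpha,\beta)}[st]\big).
\]
As $-1=1+2$ in $W_2$, the first components in \eqref{eq:comm} differ by $\iota(Y)$. So the two elements differ by $(\iota(Y),Y^2)\in\cN$. This proves the Claim.

\smallskip
We obtain a section $U(k)\to\cP/\cN$ of the natural projection. The preimage in $\cP$ of its image maps bijectively onto $\cU$, because $\cN$ maps bijectively onto $\iota(\fg')$. This preimage is the graph of a map $f$ on $\cU$ which satisfies (1)--(3) and $f(x_\gamma([t]))=tP_\gamma$. The group $\Delta$ preserves $\cN$ and permutes the $\xi_\gamma(t)$, so $f$ is $\Delta$-equivariant. The rule $f(g\delta)=f(g)$ therefore extends it to $\cU\rtimes\Delta$, and (1)--(3) remain valid.

As $\cU$ acts trivially on $D$, both sides of (4) are homomorphisms on $\cU$. They agree on $\iota(\fg')$ by (3). They vanish on the $x_\gamma([t])$, since every monomial of $P_\gamma$ contains a root vector. These elements generate $\cU$, and (4) follows.
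\end{proof}

\section{Cup products with the obstruction}\label{sec:cochain}

In this section we use Proposition~\ref{prop:f} to construct the cochain $R$ in \eqref{eq:PT}, and we prepare the computation of the local terms.

\subsection{Two identities}

The map $\hat\rho$ of \eqref{eq:o} takes values in $\cU\rtimes\Delta$. Put $f_\sigma=f(\hat\rho(\sigma))$. Parts (1)--(3) of Proposition~\ref{prop:f} give
\begin{equation}\label{eq:fsigma}
\pol f_\sigma=\sigma r+r,\qquad f_\sigma+\sigma f_\tau+f_{\sigma\tau}=o(\sigma,\tau)^2 .
\end{equation}
For a $1$-cocycle $u$ with values in $V'$, define a $k$-valued $2$-cochain by
\[
Q(u)(\sigma,\tau)=r(u_\sigma,\sigma u_\tau)+f_\sigma(\sigma u_\tau).
\]
The same definition, and everything below, applies after restriction to a group $\Gamma_v$.

For a $k$-valued cochain $c$ we write $c^2$ for its \emph{pointwise} square. The map $c\mapsto c^2$ is an additive automorphism of the cochain complex. Since $o$ has values in $\fg$, its cup product with a $V'$-valued cochain depends only on the image of that cochain in $V$.

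\begin{prop}\label{prop:Q}
Let $u$ be a $1$-cocycle with values in $V'$, and let $\varphi\in V'$. Then:
\begin{enumerate}
\item $dQ(u)=(o\cup u)^2$;
\item $Q(u+d\varphi)+Q(u)+(o\cup\varphi)^2$ is a coboundary.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $\sigma,\tau,\omega\in\Gamma$. Put
\[
u_1=u_\sigma,\qquad u_2=\sigma u_\tau,\qquad u_3=\sigma\tau u_\omega,\qquad \pi=\pol f_\sigma .
\]

(1). The four terms of $dQ(u)(\sigma,\tau,\omega)$ are
\begin{align*}
Q(u)(\tau,\omega)&=(r+\pi)(u_2,u_3)+(\sigma f_\tau)(u_3),\\
Q(u)(\sigma\tau,\omega)&=r(u_1+u_2,u_3)+f_{\sigma\tau}(u_3),\\
Q(u)(\sigma,\tau\omega)&=r(u_1,u_2+u_3)+f_\sigma(u_2)+f_\sigma(u_3)+\pi(u_2,u_3),\\
Q(u)(\sigma,\tau)&=r(u_1,u_2)+f_\sigma(u_2).
\end{align*}
Their sum is $(f_\sigma+\sigma f_\tau+f_{\sigma\tau})(u_3)$, which is $\langle o(\sigma,\tau),u_3\rangle^2$ by \eqref{eq:fsigma}.

(2). Define
\[
\kappa(\sigma)=r(\varphi,u_\sigma)+r(\varphi+u_\sigma,\sigma\varphi)+f_\sigma(\sigma\varphi)+q(\varphi).
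\]
Put $x=\varphi$, $y=\sigma\varphi$ and $z=\sigma\tau\varphi$. By Lemma~\ref{lem:inv} we have $q(\varphi)=r(y,y)$. Hence
\begin{align*}
\kappa(\tau)&=(r+\pi)(y,u_2)+(r+\pi)(y+u_2,z)+(\sigma f_\tau)(z)+r(y,y),\\
\kappa(\sigma\tau)&=r(x,u_1+u_2)+r(x+u_1+u_2,z)+f_{\sigma\tau}(z)+r(y,y),\\
\kappa(\sigma)&=r(x,u_1)+r(x+u_1,y)+f_\sigma(y)+r(y,y).
\end{align*}
The terms in $r$ add up to
\[
r(u_1+x+y,\,u_2+y+z)+r(u_1,u_2).
\]
By \eqref{eq:fsigma}, the other terms add up to
\[
f_\sigma(u_2+y+z)+f_\sigma(u_2)+\langle o(\sigma,\tau),z\rangle^2 .
\]
Thus $d\kappa=Q(u+d\varphi)+Q(u)+(o\cup\varphi)^2$.
\end{proof}

\subsection{Cocycles with values in $D$}

Write $D=D_0\oplus D_1$ with $D_i=k\Pi_i$, and decompose elements and cocycles accordingly. Let $(\,,)$ be the form on $D$ for which $\Pi$ is orthonormal, and write $(x\cup y)$ for the cup product defined by it. For $x,y\in D$ we have
\begin{equation}\label{eq:rD}
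r(x,y)=E(y,x)=(x,y)+(y_0,Ax_1).
\end{equation}
Define a $\Gamma$-equivariant map $\psi:V'\to D$ by $(\psi(v),y)=b(v,y)$ for all $y\in D$. By \eqref{eq:rD},
\begin{equation}\label{eq:psi}
\psi(x)_0=Ax_1,\qquad \psi(x)_1=A^tx_0\qquad(x\in D).
\end{equation}
The next lemma is the place where the cyclotomic twist is used.

\begin{lem}\label{lem:QD}
Let $K$ be $F$ or one of its completions, and let $t$ be a $1$-cocycle of $\Gamma_K$ with values in $D$. Then $Q(t)$ is a cocycle, and its class in $H^2(\Gamma_K,k)$ is $(t_0\cup At_1)$.
\end{lem}

\begin{proof}
Let $\Sigma=d\theta(1)\in\ft_\ad$. As a linear form on $D$, it is the sum of the coordinates. The $T_\ad$-component of $\hat\rho(\sigma)$ is $\iota(\eps(\sigma)\Sigma)$. By Proposition~\ref{prop:f}(4) and \eqref{eq:rD}, the cochain $Q(t)$ is a sum of cup products, with class
\[
(t\cup t)+(t_0\cup At_1)+\eps\cup(\Sigma t)^2 .
\]
It remains to show that the first and the last term are equal.

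For $a\in H^1(\Gamma_L,\F_2)$, with $L$ any field of characteristic different from $2$, we have $a\cup a=\eps\cup a$. This is the identity $(x,x)=(-1,x)$ for quaternion algebras. Expanding in a basis of $k$ over $\F_2$, we get $a\cup a=\eps\cup a^2$ for all $a\in H^1(\Gamma_L,k)$.

Both terms are additive over the orbits of $\Gamma_K$ on $\Pi$, so we may assume that there is a single orbit. Let $\Gamma_L$ be the stabilizer of $\alpha\in\Pi$, and let $a\in H^1(\Gamma_L,k)$ be the $\alpha$-coordinate of $t|_{\Gamma_L}$. By Shapiro's lemma, the class of $t$ is $\cores(a\cdot\alpha)$. So $\Sigma t=\cores a$, and the projection formula gives
\[
(t\cup t)=\cores(a\cup a)=\cores(\eps\cup a^2)=\eps\cup(\Sigma t)^2 .\qedhere
\]
\end{proof}

\section{Existence of lifts}\label{sec:lifts}

In this section we prove Theorems~\ref{thm:A} and \ref{thm:C}. By Proposition~\ref{prop:reduce}, we may assume \eqref{eq:H} in each proof.

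\subsection{Local fields}

\begin{thm}\label{thm:local}
If $F$ is a local field, every $\rho:\Gamma_F\to G(k)\rtimes\Delta$ has a cyclotomic lift.
\end{thm}

\begin{proof}
Let $\varphi\in V'$ have invariant image in $V$. Then $t=d\varphi$ is a cocycle with values in $D$. We have $\psi(t)=d\psi(\varphi)$, so $At_1$ is a coboundary with values in $D_0$, by \eqref{eq:psi}. By Lemma~\ref{lem:QD}, $Q(t)$ is a coboundary.

Apply Proposition~\ref{prop:Q}(2) with $u=0$. It shows that $(o\cup\varphi)^2$ is a coboundary, and hence so is $o\cup\varphi$. Local duality gives $o(\rho)=0$.
\end{proof}

\subsection{Global fields}

\begin{thm}\label{thm:global}
If $F$ is a global field, every $\rho:\Gamma_F\to G(k)\rtimes\Delta$ has a cyclotomic lift.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:local} we have $o(\rho)\in\Sha^2(\fg)$. We show that the sum \eqref{eq:PT} vanishes for every class in $\Sha^1(V)$.

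The connecting map of $0\to D\to V'\to V\to0$ sends this class into $\Sha^2(D)$, which is zero by \eqref{eq:perm}. So the class is the image of a cocycle $u$ with values in $V'$. For each place $v$, local triviality provides $\varphi_v\in V'$ such that
\[
t_v=u|_{\Gamma_v}+d\varphi_v
\]
has values in $D$.

Let $R$ be the pointwise square root of $Q(u)$. Then $dR=o\cup u$ by Proposition~\ref{prop:Q}(1). So the local classes in \eqref{eq:PT} are $c_v=[R+o\cup\varphi_v]$. Proposition~\ref{prop:Q}(2) and Lemma~\ref{lem:QD} give
\begin{equation}\label{eq:cv}
c_v^2=[Q(t_v)]=(t_{v,0}\cup At_{v,1}).
\end{equation}

Although the $t_v$ need not come from a global class, the right side of \eqref{eq:cv} does. Indeed, let $y_i\in H^1(\Gamma_F,D_i)$ be the components of the class of $\psi(u)$. By \eqref{eq:psi}, their restrictions to $\Gamma_v$ are
\[
y_0|_{\Gamma_v}=[At_{v,1}],\qquad y_1|_{\Gamma_v}=[A^tt_{v,0}].
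\]
The image of $y_0$ in $H^1(\Gamma_F,\operatorname{coker}A)$ is therefore locally trivial. It is zero by Lemma~\ref{lem:color} and \eqref{eq:perm}. As $A$ is injective, we have $y_0=Aw$ for some $w\in H^1(\Gamma_F,D_1)$. Then
\[
c_v^2=(t_{v,0}\cup Aw)=(A^tt_{v,0}\cup w)=(y_1\cup w)|_{\Gamma_v}.
\]
By reciprocity,
\[
\Big(\sum_v\inv_vc_v\Big)^2=\sum_v\inv_v(c_v^2)=0 .
\]
Hence $o(\rho)=0$ by Poitou--Tate duality.
\end{proof}

\subsection{Lifts with no new ramification}

\begin{thm}\label{thm:ram}
Assume \eqref{eq:section}, and let $S$ be as in Theorem~\ref{thm:C}. Then every $\rho:\Gamma_S\to G(k)\rtimes\Delta$ lifts to a homomorphism $\Gamma_S\to G(W_2)\rtimes\Delta$.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:twist}, it suffices to show that $o(\rho)=0$ in $H^2(\Gamma_S,\fg)$. This class is locally trivial by Theorem~\ref{thm:local}.

Let $\fz\subseteq\ft\oplus\ft_\ad$ be the graph of the section \eqref{eq:section}. Every root $\alpha'=(\alpha,\alpha)$ vanishes on $\fz$, since $2=0$ in $k$. So $U(k)$ fixes $\fz$ pointwise, and $\fg'=\fg\oplus\fz$ as a $\Gamma_S$-module. Dually, $V'=V\oplus D$.

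Let the cocycle $u$ represent a class in $\Sha^1(V)$, and write $u|_{\Gamma_v}=d\varphi_v$ for $v\in S$. We regard $u$ and the $\varphi_v$ as $V'$-valued by means of this splitting. Take for $R$ the square root of $Q(u)$. Then $dR=o\cup u$, and every term of \eqref{eq:PT} vanishes by Proposition~\ref{prop:Q}(2). The theorem follows from Poitou--Tate duality.
\end{proof}

\section{The groups which need no twist}\label{sec:plain}

In this section we decide when plain lifts exist for every representation.

\subsection{The criterion}

\begin{thm}\label{thm:class}
Let $F$ be a global field. There is a homomorphism $\Gamma_F\to G(k)$ which does not lift to $G(W_2)$ if and only if $-1$ is not a square in $F$ and there is a subset $J\subseteq\Pi$ of odd cardinality with $\sum_{\alpha\in J}\alpha\in2X$.
\end{thm}

\begin{proof}
If $-1$ is a square, then $\chi=1$, and cyclotomic lifts are plain. If there is no such $J$, the linear system $\alpha(h)=1$, $\alpha\in\Pi$, has a solution $h\in\Hom(X,\F_2)\subseteq\ft$, and Lemma~\ref{lem:twist} applies. In both cases every $\rho$ lifts, by Theorem~\ref{thm:global}.

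Conversely, suppose that $-1$ is not a square, and that $\sum_{\alpha\in J}\alpha=2\mu$ with $\mu\in X$ and $|J|$ odd. By \eqref{eq:type}, the Cartan integers of neighboring nodes are odd. Pairing $2\mu$ with $\beta^\vee$ for $\beta\in J$ shows that each node of $J$ has an even number of neighbors in $J$. As the diagram is a forest, no two nodes of $J$ are neighbors. In particular $\langle\mu,\alpha^\vee\rangle=1$ for $\alpha\in J$.

Choose root vectors with $[e_\alpha,e_{-\alpha}]=\alpha^\vee$, and put
\[
\hat x=\prod_{\alpha\in J}x_\alpha(1)\in G(W_2),\qquad e=\sum_{\alpha\in J}e_\alpha\in\fg .
\]
Then $\hat x^2=\iota(e)$, so the reduction $x\in G(k)$ has order $2$. Define $\varphi\in\fg^*$ by $\varphi|_\ft=\mu$, $\varphi(e_\alpha)=1$ for $\alpha\in J$, and $\varphi(e_\beta)=0$ for all other roots $\beta$.

We check that $\varphi$ is fixed by $x$. For $h\in\ft$ and $\alpha\in J$ we have
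\[
xh=h+\sum_{\beta\in J}\beta(h)e_\beta,\qquad
xe_\alpha=e_\alpha,\qquad
xe_{-\alpha}=e_{-\alpha}+\alpha^\vee+e_\alpha .
\]
The values of $\varphi$ change by $2\mu(h)$, $0$ and $1+1$, respectively, and all three are zero. The remaining root vectors span an $x$-stable subspace on which $\varphi$ vanishes.

For $a\in\Hom(\Gamma_F,\F_2)$, let $\rho(\sigma)=x^{a(\sigma)}$. The lifts $1$ and $\hat x$ give $o_{\rm pl}(\rho)=(a\cup a)\,e$. Since $|J|$ is odd,
\[
\varphi\big(o_{\rm pl}(\rho)\big)=a\cup a=\eps\cup a .
\]
Choose a finite place $v\nmid2$ which is inert in $F(\sqrt{-1})$, and let $a$ be the Kummer class of an element of odd valuation at $v$. Then $\inv_v(\eps\cup a)\ne0$, so $\rho$ does not lift.
\end{proof}

\subsection{Examples}

\begin{cor}\label{cor:list}
Let $F$ be a global field in which $-1$ is not a square, and let $G$ be almost simple and satisfy \eqref{eq:type}. Every homomorphism $\Gamma_F\to G(k)$ lifts to $G(W_2)$ if and only if $G$ is none of the following:
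\begin{enumerate}
\item $SL_n/\mu_d$, with $n\equiv2\pmod4$ and $d$ an odd divisor of $n$;
\item a spin or half-spin group of type $D_n$, with $n\equiv2\pmod4$ and $n\ge6$;
\item the simply connected group of type $E_7$.
\end{enumerate}
\end{cor}

\begin{proof}
If $\sum_{\alpha\in J}\alpha\in2X$, then $J$ lies in the kernel of the Cartan matrix modulo $2$. We list the nonempty subsets in this kernel, in Bourbaki's numbering, together with the class of the half-sum modulo the root lattice.

In type $A_{n-1}$ there is one only for even $n$, namely $\{1,3,\dots,n-1\}$. It has $n/2$ elements, and its half-sum is the class of order $2$. This class lies in the character lattice of $SL_n/\mu_d$ exactly when $d$ divides $n/2$.

In type $D_n$ there is the even set $\{n-1,n\}$. For even $n$ there are also $\{1,3,\dots,n-3,n-1\}$ and $\{1,3,\dots,n-3,n\}$. They have $n/2$ elements, and their half-sums are the two half-spin classes.

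In type $E_7$ there is $\{2,5,7\}$, whose half-sum is the nontrivial class. In types $E_6$, $E_8$ and $G_2$ there is none. Now apply Theorem~\ref{thm:class}.
\end{proof}

We end with a disconnected example. Let $O_{2n}$ be the orthogonal group of the quadratic form $\sum_{i=1}^nx_iy_i$.

\begin{cor}
Let $F$ be a local or global field. Every homomorphism $\Gamma_F\to O_{2n}(k)$ lifts to $O_{2n}(W_2)$.
\end{cor}

\begin{proof}
We have $O_{2n}=SO_{2n}\rtimes\Delta$, where $\Delta$ is generated by the reflection which exchanges $x_n$ and $y_n$. This reflection preserves a pinning. It fixes the cocharacter $(n-1,\dots,1,0)$, which takes the value $1$ on every simple root. Apply Lemma~\ref{lem:twist} and Theorem~\ref{thm:A}.
\end{proof}

\end{document}
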